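\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Prob}{P}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lat}{lat}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Esc}{\mathrm{Esc}}
\newcommand{\Irr}{\mathrm{Irr}}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}

\begin{document}
\title{A slower prey can escape on the square lattice.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Red and blue particles interact on $\mathbb{Z}^2$. Red particles spread to neighboring vacant sites at rate $1$. Blue particles take over neighboring red sites at rate $\lambda$ and cannot enter vacant sites. We prove that there is $\lambda_0>1$ such that red survives with positive probability for every $\lambda\in[1,\lambda_0)$, as conjectured by Kordzakhia and by Martin. For the same rates, the radius of a finite cluster has an exponential tail. No curvature hypothesis on the Richardson limit shape is made.
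\end{abstract}

\section{Introduction}

Chase-escape is a predator-prey model in which each site of a graph is vacant, red or blue. A vacant site turns red at a rate equal to the number of its red neighbors. A red site turns blue at rate $\lambda$ times the number of its blue neighbors, and then stays blue. We take the graph to be $\mathbb{Z}^2$ and start with one red particle at the origin and one blue particle at $(-1,0)$. The \emph{cluster} $\cC$ is the set of sites that are ever occupied, and red \emph{survives} if $\cC$ is infinite.

On a homogeneous tree of degree $d+1$ this is essentially the Escape model of Kordzakhia \cite{Ko}, who found the critical value $(2d-1)+\sqrt{(2d-1)^2-1}$. So on a tree the prey can outrun a much faster predator. See \cite{Bo,Kor} for other trees and for complete graphs. On $\mathbb{Z}^2$ it is easy to see that red can survive when $\lambda<1$ \cite{DJT}. Kordzakhia conjectured in 2003, as did Martin, that red can also survive when it is strictly slower than blue; see \cite{TKL}. Simulations put the threshold near $\lambda=2$ \cite{TKL,KGD}. The closest rigorous result is that of Durrett, Junge and Tang \cite{DJT}, for oriented lattices of high dimension with passage times resembling Bernoulli percolation. We prove the conjecture.

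\begin{theorem}\label{main}
There exists $\lambda_0>1$ such that, for all $\lambda\in[1,\lambda_0)$, red survives on $\mathbb{Z}^2$ with positive probability.
\end{theorem}

We deduce this from the fact that large clusters rarely die.

\begin{theorem}\label{tail}
There exist $\lambda_1>1$ and $c,C>0$ such that, for all $\lambda\in[1,\lambda_1)$ and all $n$,
\[
\Prob_\lambda[\,\cC\text{ is finite and contains a site }x\text{ with }|x|\ge n\,]\le Ce^{-cn}.
\]
\end{theorem}

We use the classical fluctuation bounds for the Richardson model and one recent result, the differentiability of its limit shape \cite{OA}. These are stated in Section \ref{sec:prelim}. Uniform curvature, which Kordzakhia and Lalley \cite{KL} assume for a related model, is not needed. The constant $\lambda_0$ is not explicit.

Almost all the work is done at $\lambda=1$. We bound from below the odds that a cluster which comes within distance $R$ of a line goes on to reach it. Once these odds are large at a single scale, a contour argument applies, and it is stable under a small change of $\lambda$.

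A red particle added at an exposed point of a dying cluster travels a distance $R$ with probability about $R^{-1/2}$ or more. The difficulty is that a spiky cluster may have very few exposed points. Sections \ref{sec:rich}--\ref{sec:seeds} prepare the tools. Section \ref{sec:first} gives a weak bound on the odds that holds whatever the shape of the cluster. Section \ref{sec:improve} shows that such a bound forces the cluster to have many exposed points, which in turn improves the bound. The theorems are proved in Section \ref{sec:end}.

\section{Preliminaries.}\label{sec:prelim}

\subsection{The percolation structure.}
Let $\lambda=1$. Following Harris \cite{Ha}, place arrows on each directed edge at the times of independent Poisson processes of rate $1$. An arrow from a red site to a vacant site turns its head red. An arrow from a blue site to a red site turns its head blue. Other arrows do nothing. A \emph{path} moves forward in time, waiting at sites and jumping along arrows. A path that starts at a red point stays red as long as it contains no blue point. Every blue point is the end of a path of blue points, its \emph{ancestry}.

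We use two standard facts. First, given the trajectory of the process, the arrows form a Poisson process on the set of edges and times at which they would have no effect. Second, suppose that $A_1,\dots,A_k$ concern the arrows on disjoint finite sets of edges, each read from its own stopping time on. Then the probability that all of these times are finite and all the $A_i$ occur is at most the product of the probabilities of the $A_i$ for fresh arrows. (The associated martingales have no common jumps.)

\subsection{Passage times.}
Let $\tau(A,H)$ be the first time at which a path from $A\times\{0\}$ reaches $H$. The set of sites reached by time $t$ is the Richardson model, and it has the law of a ball in first passage percolation with exponential weights. The same holds backward in time. Let $\mu$ be the limiting norm. We use the following results.
\begin{itemize}
\item For $|z|\ge2$ and $u\ge0$, $\Prob[|\tau(0,z)-\E\tau(0,z)|\ge u|z|^{1/2}]\le Ce^{-cu}$ \cite{Ke,DHS}.
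\item For $|z|\ge 2$, $0\le\E\tau(0,z)-\mu(z)\le C|z|^{1/2}\log|z|$ \cite{Al}.
\item The norm $\mu$ is differentiable, and hence $C^1$, on $\mathbb{R}^2\setminus\{0\}$ \cite{OA}.
\end{itemize}
The paper \cite{OA} is a preprint. The statement we take from it is the part that is accompanied by a Lean formalization; we do not use its strict convexity theorem.

Throughout, $R$ is large and $\eta\in(0,10^{-7})$ is fixed but arbitrary. Put
\[
g=R^{1/2+2\eta},\quad L=(\log R)^{1/2},\quad T=(\log R)^{A},\quad e_m(z)=(|z|+m)^{1/2+\eta},
\]
where $A=A(\eta)$ is large. The first two results give
\begin{equation}\label{conc}
\Prob[|\tau(0,z)-\mu(z)|>e_m(z)]\le C\exp\{-(|z|+m)^c\}.
\end{equation}
A quantity is \emph{negligible} if it is $O(R^{-100})$. The arrows are \emph{regular} if two conditions hold for all starting sites within distance $R^2$ of the place under study and all starting times up to $R^4$. The passage time for each displacement $z$ is within $2e_T(z)$ of $\mu(z)$, and
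\begin{equation}\label{speed}
\text{a path of duration $t$ moves a distance at most $C_0(t+\log R)$.}
\end{equation}
The first condition fails with probability smaller than any power of $R$. By counting paths, the second fails with negligible probability if the absolute constant $C_0$ is large. For regular arrows, passage times over distances $O(R)$ are given by $\mu$ up to $o(g)$.

We fix, in this order, a large constant $K_0$, a small $\gamma$, the number $\gamma_1=\gamma/200$, a number $\gamma_2$ much smaller than $\gamma_1$, and $K$ such that $\sqrt K$ is much larger than $C_0+K_0+1/\gamma_1$. Constants $c,C$ never depend on $R$. In products such as $C\gamma$ or $C\gamma_2$ the constant is absolute.

\subsection{Windows.}
A \emph{window} of scale $R$ is given by a center $o\in\mathbb{R}^2$ and a unit normal $\nu$. Write $\hgt(y)=(y-o)\cdot\nu$ for the height of $y$, and $\lat(y)$ for the perpendicular coordinate. Let $D$ be the set of sites within distance $KR$ of $o$, and let $\Lambda=\{y\in D:\hgt(y)<0\}$. The \emph{goal} is $\{y\in D:0\le\hgt(y)\le2\}$. The \emph{rim} is the set of sites outside $D$ adjacent to $\Lambda$. The window is \emph{entered} if a site of $\Lambda$ within distance $R$ of $o$ is ever occupied, and \emph{hit} if a site of the goal is. Let $E$ be the event that it is entered and never hit.

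A \emph{driven process} lives on $D$ and the rim, and starts with all sites vacant. The sites of $D$ follow the rules with $\lambda=1$. At time zero and right after each jump, a controller may change rim sites from vacant to red and from red to blue, as a function of the current configuration. We again write $\cC$ for the set of sites ever occupied, and $\cG$ for the $\sigma$-field of the trajectory. Every site of $\cC$ is connected in $\cC$ to the rim. Outside a negligible event all jumps occur before time $R^3$. We say that the window \emph{has odds $h$} if, for every controller,
\[
\Prob[\text{hit}]\ge h\Prob[E]-R^{-50}.
\]

\begin{proposition}\label{product}
Take $k$ initially vacant windows with scales $R_i$ and odds $h_i$, whose disks and rims are disjoint. Run chase-escape with $\lambda=1$, or a driven process whose disk contains these disks and rims. Let $Y_i$ be $0$ if the $i$th window is hit, $1+h_i$ if it is entered and not hit, and $1$ otherwise. Then
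\[
\E\prod_i Y_i\le\prod_i(1+R_i^{-50}).
\]
If all $R_i=R$ and $h_i=h$, then $\E_\lambda\prod Y_i\le3^k$ for $\lambda$ in a neighborhood of $1$ that depends only on $R$ and $h$.
\end{proposition}

\begin{proof}
For one window, define a function $V$ of the configuration on $\Lambda$, the goal and the rim by backward induction. Put $V=0$ if a goal site is occupied. Otherwise let $V$ be the larger of two numbers. One is the largest value of $V$ after a single change on the rim. The other is the rate-weighted average of $V$ over the possible jumps of the driven process, or the payoff $Y$ if no jump is possible. A controller who always takes the maximizing option earns $V$. So at the vacant configuration
\[
V=1-\Prob[\text{hit}]+h\Prob[E]\le1+R^{-50}.
\]

In the larger process, changes on the rim and hits from the far side of the goal do not increase $V_i$, and the remaining jumps give it a nonpositive drift. Each jump changes at most one $V_i$. Hence $\prod V_i$ is a supermartingale, and its limit is at least $\prod Y_i$. Finally, $V$ is continuous in $\lambda$, and up to lattice translations there are finitely many windows of scale $R$.
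\end{proof}

\section{The Richardson model on the square lattice}\label{sec:rich}

Choose a point of $\{\mu\le1\}$ of largest Euclidean norm. Its direction, and the three rotations of that direction by right angles, are the \emph{axes}. Take orthonormal coordinates $(y_1,y_2)$ with $y_1$ along an axis. For $|p|\le1$ put
\[
f(p)=\max_{\mu(y)\le1}(y_1+py_2),\qquad\varphi_p(y)=\frac{y_1+py_2}{f(p)},\qquad\ell_p=\mu-\varphi_p\ge0 .
\]
Let $v_p$ be a maximizer, so that $\mu(v_p)=\varphi_p(v_p)=1$. Its direction tends to the axis as $p\to0$. Since $\mu$ is differentiable, different slopes have different $v_p$, and $f$ is strictly convex. Let $e$ be the unit vector with $\varphi_p(e)=0$ and $e_2>0$, and write $y=\varphi_p(y)v_p+y_\perp e$. We drop the index $p$ when it is fixed.

The first proposition replaces a curvature hypothesis. At distance $s$, fast paths in the direction $v_p$ stay within an angle of about $a(s)$. The wider this angle is, the more well separated directions there are.

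\begin{proposition}\label{slopes}
Almost every $p\in(-\gamma_2,\gamma_2)$ has the following properties.
\begin{enumerate}
\item[(a)] There are $c>0$ and slopes $p_k\downarrow p$ such that $v_{p_k}\to v_p$, and $\ell(y)\ge cy_\perp^2/|y|$ holds for the slope $p$ and for each slope $p_k$.
\item[(b)] For large $s$ there is a nonincreasing $\zeta(s)\in[cs^{-1/4},1]$ with
\[
\ell_p(y)\ge c\zeta(s)|y_\perp|-Cs^{-1/2}|y| .
\]
The function $a(s)=s^{-1/2}/\zeta(s)$ satisfies $a(s)\le Ca(s')$ for $s'\le s$.
\item[(c)] For large $s$ there are $n\ge c/(\zeta(s)\log^3s)$ disjoint intervals $J_1,\dots,J_n$ of length $\zeta(s)$ in $[-\gamma_2,\gamma_2]$ such that, for $q\in J_j$ and $q'\in J_k$,
\[
\ell_q(y)+\ell_{q'}(y)\ge c(j-k)^2s^{-1/2}|y| .
\]
\end{enumerate}
\end{proposition}

We call such a $p$ \emph{good} if, in addition, $v_p$ is within angle $\gamma_2$ of the axis and $\varphi_p$ vanishes on no nonzero lattice vector.

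For the second proposition fix any slope, and define $\psi$ and $N$ in one of two ways:
\begin{enumerate}
\item[(i)] $\psi(u)=\theta|u|$ and $N=\theta/g$, where $R^{-2/5}\le\theta\le1$;
\item[(ii)] $\psi(u)=\theta_bu^++2b|u|$ and $N=b^9$, where $R^{-1/20}\le b\le R^{-\eta}$ and $\theta_b=\ell(v+be)/b$.
\end{enumerate}
Given a half-plane $H=\{\varphi\ge d\}$ and a time $S$, call $(y,t)$ \emph{connected} if a path leads from it to $H\times\{S\}$. The origin is a \emph{tip} if $(0,0)$ is connected and every connected $(y,t)$ with $t\ge0$ and $|y|\le3KR$ satisfies
\begin{equation}\label{tip}
t\le\varphi(y)+\psi(y_\perp)+Ce_L(y).
\end{equation}

\begin{proposition}\label{tips}
Let $d$ be uniform on an interval of length $O(R)$ containing $[K_0R-g,2K_0R+g]$, and let $S$ be uniform on $[d-g,d+3g]$. Let $\Irr$ be an event of probability at most $T^{-5}$ that depends only on the arrows in the time interval $[0,T]$ and on independent randomness. Then, uniformly in the slope,
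\[
\Prob[\text{the origin is a tip and $\Irr$ fails}]\ge cN/g .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{slopes}]
If $f'(p)$ exists and $\mu(y)=1$, the definition of $f(p+t)$ gives
\begin{equation}\label{dual}
t\,(y_2-f'(p))\le f(p)\ell_p(y)+\big[f(p+t)-f(p)-tf'(p)\big].
\end{equation}
Also $|y_\perp|\le C|y_2-f'(p)|+C\ell_p(y)$. Let $P_M$ be the set of $p$ for which the bracket is at most $Mt^2$ for all $|t|\le1/2$. A convex function is twice differentiable almost everywhere, so almost every $p$ lies in some $P_M$. All but countably many points of $P_M$ are limits from the right of points of $P_M$. Optimizing over $t$ in \eqref{dual} gives (a).

For $\delta=2^{-i}$, call a dyadic interval of length $t$ \emph{heavy} if the measure $df'$ gives it mass at least $\delta/t$. Let $\zeta$ be the smallest $t$ such that the dyadic interval of length $t$ containing $p$, or one of its two neighbors, is heavy. Define $\zeta(s)$ by taking $\delta\in(s^{-1/2}/2,s^{-1/2}]$. Strict convexity gives $\zeta(s)\downarrow0$, and $p\in P_M$ gives $\zeta\ge c\delta^{1/2}$. The parent of an interval that is heavy for $\delta/2$ is heavy for $\delta$, so $\delta/\zeta$ does not increase with $i$. By minimality of $\zeta$, the bracket in \eqref{dual} is at most $3\delta$ for $t=\pm\zeta/2$. This proves (b).

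For each $i$, heavy intervals have $O(i)$ possible lengths $t$. Whenever fewer than $1/(ti^3)$ heavy intervals of length $t$ lie in $[-\gamma_2,\gamma_2]$, discard them and their neighbors. This discards a set of measure $O(i^{-2})$, so almost every $p$ is discarded only finitely often. Let the $J_j$ be every fourth heavy interval of length $\zeta$, from left to right. For $q<q'$ as in (c) and $\mu(y)=1$,
\begin{align*}
f(q)\ell_q(y)+f(q')\ell_{q'}(y)&\ge f(q)+f(q')-2f\big(\tfrac{q+q'}2\big)\\
&=\int_q^{q'}\min(u-q,q'-u)\,df'(u)\ge c(j-k)^2\delta .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{tips}]
Fix $H$, and let $\xi_s$ be the Richardson process run backward from $H$. Thus $(y,t)$ is connected when $y\in\xi_{S-t}$. For regular arrows the lower edge of $\xi_s$ is within $o(g)$ of the line $\varphi=d-s$. Sites at distance more than $R^2$ play no role and are ignored. Call $x\in\xi_s$ a \emph{contact} if
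\[
\varphi(y-x)+\psi(y_\perp-x_\perp)\ge0\quad\text{for all }y\in\xi_s .
\]
Since $\psi$ is subadditive, for every real $u$ a minimizer of $\varphi(y)+\psi(y_\perp-u)$ over $\xi_s$ is a contact.

\begin{claim}\label{contacts}
For regular arrows and at least half of the times $S\in[K_0R,2K_0R]$, the set $\xi_{S-T}$ has $cNR$ contacts with $|x_\perp|\le R$, at mutual distances at least $T^3$.
\end{claim}

\begin{proof}
In case (i) the minimizer has $|x_\perp-u|\le g/\theta$, and the claim follows.

In case (ii) put $m=b^{-7}$. For $|i|\le R/m$ let $F_s(i)$ be the minimum of $\varphi$ over the sites of $\xi_s$ with $y_\perp\in[im,(i+1)m)$. Put $t=(m/b)\mu(v+be)=m/b+\theta_bm$ and $\epsilon=C(m/b)^{1/2+\eta}=o(b^2m)$. Moving in the directions $-v$ and $-(v+be)$ gives
\begin{gather*}
\Delta_s(i):=F_{s-t}(i)-t+\epsilon-F_s(i)\ge0,\\
F_s(i)\le F_{s-t}(i+1)-m/b+\epsilon=F_s(i+1)+\theta_bm+\Delta_s(i+1).
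\end{gather*}
The integral of $\Delta_s(i)$ over $s$ telescopes, so its average is at most $\epsilon+Ctg/R\le2\epsilon$. Hence $\sum_i\Delta_s(i)=o(b^2R)$ for at least half of the times.

Fix such a time. The sequence $F_s(i)-bmi$ falls by $(1-o(1))bR$ over the range $|i|\le R/(2m)$, and it falls by at most $Cm+\Delta_s(i+1)$ in one step. So it sets at least $cbR/m$ record lows in this range. At a record, $F_s(i-k)\ge F_s(i)-bmk$ for all $k\ge0$. By the maximal inequality, all but $o(bR/m)$ indices $i$ satisfy $\sum_{l=1}^k\Delta_s(i+l)\le bmk$ for all $k$. For these, $F_s(i+k)\ge F_s(i)-(\theta_b+b)mk$. If $i$ has both properties, the minimizer for $u=im$ has $|x_\perp-u|\le Cm/b$. This gives $cb^2R/m=cb^9R$ contacts at mutual distances at least $m$.
\end{proof}

Let $x_0$ be a contact of $\xi_{S-T}$, and put $\tilde\psi(u)=\psi(u)+|u|^{1/2}$. Let $x$ minimize $\varphi(y)+\tilde\psi((y-x_0)_\perp)$ over $\xi_S$. Every site of $\xi_S$ is within $CT$ of $\xi_{S-T}$, so $|x-x_0|\le CT^2$. By subadditivity,
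\begin{equation}\label{fine}
\varphi(y-x)+\tilde\psi(y_\perp-x_\perp)\ge0\quad\text{for all }y\in\xi_S .
\end{equation}
If $y\in\xi_{S-t}$, then $\xi_S$ contains a site next to $y-t'v$, where $t'=(t-Ce_T(t))^+$. Applying \eqref{fine} to that site gives \eqref{tip}, centered at $x$, with $e_T$ in place of $e_L$. This is enough when $|y-x|\ge cT$, and otherwise it forces $t<T$.

The arrows in the time interval $[0,T]$ are independent of $\xi_{S-T}$. By \eqref{conc}, with conditional probability $1-o(1)$ we may use $e_L$ in place of $e_T$ for all $t\le T$ and all $y$ within $CT^2$ of $x_0$. With conditional probability $1-O(1/T)$, no translate of $\Irr$ to a site within $CT^2$ of $x_0$ occurs. Then $x$ is a tip at which $\Irr$ fails.

Let $\pi(d,S)$ be the probability in the proposition for fixed $d$ and $S$. By Claim \ref{contacts} and translation invariance, the average over $S\in[K_0R,2K_0R]$ of $\sum_x\pi(d-\varphi(x),S)$ is at least $cNR$. Here the sum is over sites with $|x_\perp|\le2R$ and $|d-\varphi(x)-S|\le g$. Each unit range of $\varphi$ contains $O(R)$ of these sites. Averaging over $d$ in a unit interval therefore gives
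\[
\int_{K_0R}^{2K_0R}\int_{S-g}^{S+g}\pi(d,S)\,dd\,dS\ge cNR .\qedhere
\]
\end{proof}

\section{Two Richardson processes.}\label{sec:two}

As in \cite{Ko,KL}, we compare the occupied set and the blue set with Richardson processes. For a half-plane $H$ and finite sets $O\supset B\ne\emptyset$ disjoint from it, put
\[
\Phi(O)=-\E\tau(O,H),\qquad G=\Phi(O)-\Phi(B)\ge0 .
\]
Thus $G$ is the expected lead of $O$ over $B$. Differences of expected passage times were used to prove coexistence by H\"aggstr\"om and Pemantle \cite{HP}. In the first passage picture,
\[
\partial_w\Phi(O):=\Phi(O\cup\{w\})-\Phi(O)=\E\big(\tau(O,H)-\tau(w,H)\big)^+,
\]
which decreases in $O$. Conditioning on the first jump gives
\begin{equation}\label{one}
\sum_{x\in O,\ w\notin O,\ w\sim x}\partial_w\Phi(O)=1 .
\end{equation}

\begin{proposition}\label{sub}
In chase-escape with $\lambda=1$, let $O_t$ and $B_t$ be the occupied and blue sets. Until $O_t$ meets $H$, the process $G_t$ is a submartingale with jumps of size at most $1$. If $t_*$ is a bounded stopping time before then, $\Gamma\ge1$, and $[G]$ is the sum of the squared jumps, then
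\[
\E\min([G]_{t_*},\Gamma^2)\le3\Gamma\E G_{t_*}.
\]
\end{proposition}

\begin{proof}
The only growth suppressed in either set is along edges from a blue site $x$ to a vacant site $w$. By \eqref{one}, the drift of $G$ is the sum over these edges of $\partial_w\Phi(B)-\partial_w\Phi(O)\ge0$.

For the inequality we may assume $G_0<\Gamma$. Let $t'$ be the minimum of $t_*$ and the first time that $G\ge\Gamma$. Then $\E[G]_{t'}\le\E G_{t'}^2\le(\Gamma+1)\E G_{t'}$, and $\Gamma\Prob[t'<t_*]\le\E G_{t'}\le\E G_{t_*}$.
\end{proof}

Next we show that chances of escape in different directions add up. Fix a good $p$ and slopes $q_j\in J_j$, with $s=R$ in Proposition \ref{slopes}(c). Note that $n=O(R^{1/4})$. Write $\varphi_j=\varphi_{q_j}$. Let $O$ have diameter $O(R)$, and let
\[
H_j=\{\varphi_j\ge\max\nolimits_O\varphi_j+d_j\},\qquad 2R\le d_j\le CR .
\]
Let $G_j$ be the corresponding leads and $X=\sum G_j$. Take independent $S_j$ uniform on $[d_j-g,d_j+3g]$, and put
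\[
\Esc_j=\{\tau(O,H_j)\le S_j<\tau(B,H_j)\}.
\]

\begin{proposition}\label{add}
Up to negligible errors,
\[
\Prob\Big[\bigcup_j\Esc_j\Big]\ge R^{-3\eta}\min(1,X/g).
\]
If $X\le g$, then also $\sum_{j,k}\Prob[\Esc_j\cap\Esc_k]\le R^{2\eta}X/g$.
\end{proposition}

\begin{proof}
We omit errors smaller than any power of $R$. If some $G_j>2g$, then $\Prob[\Esc_j]\ge1/4$. So assume that all $G_j\le2g$, and put $\Delta_j=\tau(B,H_j)-\tau(O,H_j)$. Then $\Prob[\Esc_j]=G_j/4g$, and $\Prob[\Esc_j\cap\Esc_k]\le\E[\Delta_j\Delta_k]/g^2$ for $j\ne k$.

The optimal paths from $O$ and from $B$ to $H_j$ stay in the set of $(y,s)$ such that $y$ is within $\mu$-distance $s+g$ of $O$ and $\varphi_j(y)\ge\max_O\varphi_j+s-Cg$. Suppose $(y,s)$ lies in this set for both $j$ and $k$, and let $x\in O$ be $\mu$-nearest to $y$. Then $(\ell_{q_j}+\ell_{q_k})(y-x)\le Cg$. By Proposition \ref{slopes}(c),
\[
s\le t:=CR^{1+2\eta}/(j-k)^2 .
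\]
If $t\le R$, then $\Delta_j$ and $\Delta_k$ are therefore conditionally independent given the arrows up to time $t$. Hence $\E[\Delta_j\Delta_k]=\E[G_j(t)G_k(t)]$, where $G_j(t)$ is the lead of the Richardson process from $O$ over the one from $B$.

By \eqref{one}, along a Richardson process $\Phi$ minus time is a martingale with jumps at most $1$ and predictable variation at most $t$. Bernstein's inequality for martingales gives $G_k(t)\le G_k+R^\eta\sqrt t$. So $\E[\Delta_j\Delta_k]\le G_j(G_k+R^\eta\sqrt t)$. For the $O(R^\eta)$ indices $k$ with $t>R$ we use $\Delta_k\le Cg$. Altogether
\[
\sum_{j,k}\Prob[\Esc_j\cap\Esc_k]\le C(X/g)(X/g+R^\eta).
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Seeds.}\label{sec:seeds}

We now describe a local modification that revives a dying cluster. It contains a marker, which will let us bound the number of ways in which one configuration can arise.

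Consider a driven process, with the arrows $\omega$ extended to all of $\mathbb{Z}^2$, and suppose that $E$ occurs. A site is \emph{long-lived} if it is red for a time at least $R^{-\eta}$. Suppose we are given a $\cG$-measurable set $\mathcal{X}\subset\cC$ of long-lived sites within distance $\sqrt KR$ of $o$. Each $x\in\mathcal{X}$ comes with a $\cG$-measurable \emph{needle}. This is a self-avoiding lattice path $u_1,\dots,u_m=w$ outside $\cC$, with $m\le CL$, with $u_1$ adjacent to $u_0=x$, and with $u_j$ adjacent to $u_{j+3}$ for some $1\le j\le m-4$.

Let $t_x$ be the time at which $x$ turns blue, and put $t_1=t_x+1$. The \emph{pattern} occurs if the only arrows into or out of the needle during $[t_x-R^{-\eta},t_1]$ are the following, all after $t_x$ and in this order:
\begin{gather*}
u_1\to\dots\to u_{j+2},\qquad u_0\to u_1\to\dots\to u_j\to u_{j+3},\\
u_{j+2}\to u_{j+3}\to\dots\to u_m,\qquad u_j\to u_{j+1}\to u_{j+2}.
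\end{gather*}
None of these arrows has any effect in $\omega$. So, given $\cG$, the pattern has probability at least $\exp\{-CL\log L\}=R^{-o(1)}$.

Now form $\omega^+$ by adding an arrow $\mathbf a$ from $x$ to $u_1$ at a time $t\in(t_x-R^{-\eta},t_x)$. At time $t_1$ the sites $u_1,\dots,u_{j+2}$ are blue and the rest of the needle is red. The marker is the arrow $u_j\to u_{j+3}$, which goes from a blue site to a vacant one. Because of it,
\begin{equation}\label{mark}
\text{every $(u_i,t_1)$ can be reached by a path from the blue point $(x,t_x)$.}
\end{equation}
Discrepancies between the two processes spread along paths. By \eqref{speed}, reactions of the controller cannot reach the ball of radius $KR/2$ within time $\sqrt KR$, and everything below takes place in that range. There the processes differ only on the needle and at points reachable from the needle at time $t_1$.

Let $\cC^+$ consist of $\cC$ and its neighbors. The \emph{sources} are the points $(u_i,t_1)$ with $i\le j+2$, and the points $(y,s)$ with $y\in\cC^+$ that are reachable from the needle at time $t_1$. Let $H$ be a half-plane at distance of order $K_0R$, and let $S\le t_1+4K_0R$. A \emph{flight} is a path $\pi$ from $(w,t_1)$ to $H\times\{S\}$ that ends above the goal, provided that no path leads from a source to $H\times\{S\}$. The permitted pairs $(H,S)$ will be specified in each application. We call $\mathbf a$ a \emph{seed} of $\omega^+$ if $\omega$ is regular, $E$ occurs in $\omega$, $x\in\mathcal{X}(\omega)$, the pattern occurs, and there is a flight.

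\begin{proposition}\label{seed}
Let $\mathbf a$ be a seed of $\omega^+$. Let $\bar\pi$ be the path that takes $\mathbf a$, follows the red arrows of the pattern, and then follows $\pi$.
\begin{enumerate}
\item[(a)] The path $\bar\pi$ is red in $\omega^+$. In particular, the window is hit.
\item[(b)] Let $\mathbf a'$, with tail $x'$, be a later seed of $\omega^+$ that is not an arrow of the pattern of $\mathbf a$. Then $\bar\pi$ does not use $\mathbf a'$. Moreover $x\in\cC(\omega^+-\mathbf a')$ and $x'\in\cC(\omega^+-\mathbf a)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The path $\pi$ avoids $\cC^+$, since otherwise it would contain a source. Take a blue point of $\omega^+$ outside $\cC^+$, and follow its ancestry back until time $t_1$ or until it meets $\cC^+$. We arrive at a blue site of the needle, or at a neighbor of $\cC$ that is occupied only in $\omega^+$. Either way we arrive at a source. So $\pi$ has no blue point, which proves (a).

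Suppose $\pi$ uses $\mathbf a'$. Then $x'\notin\cC^+$, so the blue point $(x',t_{x'})$ is reachable from a source. The path $\pi$ stays in the needle of $\mathbf a'$ until time $t_{x'}+1$. By \eqref{mark} a path from a source joins $\pi$, which is impossible.

Since $x$ is occupied before $\mathbf a'$ occurs, $x\in\cC(\omega^+-\mathbf a')$. Finally, suppose $x'\notin\cC(\omega)$. Then deleting $\mathbf a'$ from $\omega$ preserves the trajectory, the pattern and $\pi$, and creates no new paths. By the proof of (a), the window is hit in $\omega^+-\mathbf a'$. This contradicts the fact that $\mathbf a'$ is a seed.
\end{proof}

To produce flights, let $\omega^*$ consist of the arrows after $t_1$ with tails outside $\cC$, together with independent arrows on the remaining edges. Given $\cG$, it is a fresh percolation structure, independent of the pattern. \emph{If $(w,t_1)$ is connected to $H\times\{S\}$ in $\omega^*$ and no source is, then the same holds in $\omega$.} To see this, cut a path from $(w,t_1)$ at its first visit to $\cC^+$, and a path from a source at its last visit.

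Suppose that each $x\in\mathcal{X}$ has an event that is independent of the pattern given $\cG$, has conditional probability at least $q$, and yields a flight when $\omega$ is regular. The Mecke formula for Poisson processes then gives
\begin{equation}\label{mecke}
\E[\text{number of seeds}]\ge R^{-\eta-o(1)}\,q\,\E[|\mathcal{X}|;E]-R^{-90}.
\end{equation}

\section{A first bound on the odds.}\label{sec:first}

\begin{proposition}\label{first}
Let $p$ be good and $\kappa_0=10^{-4}$. For large $R$, every window whose normal is within angle $\gamma_2$ of an axis has odds $R^{\kappa_0}a(R)$.
\end{proposition}

\begin{proof}
Take $o=0$, and let $n$ and $J_j$ be as in Proposition \ref{slopes}(c) with $s=R$. Then $n/g\ge R^{-3\eta}a(R)$, so we must beat $n/g$ by a small power of $R$. For slopes in $J_j$,
\begin{equation}\label{tilt}
\varphi_j(y)=c_*\hgt(y)+O(\gamma_2|y|),\qquad c_*=1/f(0).
\end{equation}

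On $E$, define the envelope $U(u)=\max_{y\in\cC}\big(\hgt(y)-\gamma|\lat(y)-u|\big)$. It is piecewise linear with slopes $\pm\gamma$. Each of its local maxima corresponds to a site of $\cC$, which we call a \emph{peak}. Put $\rho=R^{0.999}$. An interval $[l_1,l_2]$ of length at least $\rho$ is \emph{deep} if $U(l_1)=U(l_2)\ge-3R$ and $U$ exceeds this value by $\gamma_1(l_2-l_1)$ somewhere inside.

\begin{claim}\label{dichotomy}
In the range $|u|\le R/(2\gamma_1)$ there is a deep interval, or there are $c(R/\rho)^{1/2}$ peaks of height at least $-3R$.
\end{claim}

\begin{proof}
Suppose there is no deep interval. Call $I$ \emph{flat} if the oscillation of $U$ on $I$ is at most $8\gamma_1|I|$. We have $U(0)\ge-2R$ and $U\le1$. So $U\ge-3R$ on one half of the range, and that half is flat.

Bisect a flat interval $I$. In each half, take the running minimum of $U$ from either end up to the lowest point. The set on which $U$ equals this running minimum has total length at most $32\gamma_1|I|/\gamma=0.16|I|$. The rest consists of excursion intervals. Each of these contains a peak, and each is flat or shorter than $\rho$. Repeat the procedure on those of length at least $\rho$. After $\log_2(R/\rho)+O(1)$ rounds all intervals are shorter than $\rho$. Since $0.84>2^{-1/2}$, their total length is at least $cR(\rho/R)^{1/2}$.
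\end{proof}

\medskip
\emph{Case 1: many peaks.} Let $E_1\subset E$ be the event that there are $c(R/\rho)^{1/2}$ such peaks. Take one of them as the origin, so that $\cC\subset\{\hgt\le\gamma|\lat|\}$.

Put $k=\lceil200/\eta\rceil$. Outside a negligible event, no ball of radius $\log R$ contains more than $k$ short-lived sites. The cluster meets each of $k+1$ concentric lattice squares of bounded size around the peak. Follow each square from the middle of its top side until it first meets $\cC$. One of the sites met is long-lived, and we put it in $\mathcal{X}$. Its needle runs back along the square, passes around a unit square, and rises by a further bounded amount to $w$. Thus $|\mathcal{X}|\ge cR^{0.0005}$ on $E_1$.

Take $t_1$ as time zero. By \eqref{speed}, all sources lie in
\[
Y=\{(y,s):\ \hgt(y)\le\gamma|y|+C_\eta,\ \ s\ge(|y|/C_0-2\log R)^+\}.
\]
Choose $w$ on the vertical through the peak, at height about $3C_\eta$. Let $w=w_0,\dots,w_M=w'$ be a monotone lattice path along this vertical up to height $L'=C_1\gamma\log R$, where $C_1$ is a large absolute constant. For a small absolute $\epsilon$, put $t_2=M\epsilon$. The \emph{run} is the event that
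\begin{itemize}
\item each edge $w_i\to w_{i+1}$ has an arrow in the slot $(i\epsilon,(i+1)\epsilon)$;
\item no path from $Y$ that avoids these slots reaches any $w_i$ by time $(i+1)\epsilon$, or moves a distance $L'/4$ by time $t_2$.
\end{itemize}
The two conditions are independent. The first has probability at least $R^{-C\gamma}$. The expected number of self-avoiding paths with $l$ jumps within time $t$, from or to a given site, is at most $(4t)^l/l!$. Since $w_i$ is at distance at least $c(i+1)$ from the sites of $Y$, the second condition has probability at least $1/2$. On the run, no path from $Y$ uses a slot.

Apply Proposition \ref{tips}(ii) at $(w',t_2)$, with $b=R^{-\eta}$ and one slope from each $J_j$. This gives half-planes $H_j$ and independent uniform times $S_j$ such that $w'$ is a tip for $(H_j,S_j)$ in $\omega^*$ with probability at least $cR^{-9\eta}/g$. Because $\mu$ is $C^1$, we have $\theta_b=o(1)$ uniformly in $j$. So \eqref{tip} and \eqref{tilt} show that each connected point $(y,t_2+t)$ satisfies
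\begin{equation}\label{climb}
t\le c_*(\hgt(y)-L')+\gamma(|y|+\log R).
\end{equation}
For $C_1$ large and $\gamma$ small, this fails whenever $\hgt(y)\le\gamma|y|+L'/3$ and $t\ge(|y|/C_0-3\log R)^+$. Hence the run and a tip together give a flight.

A tip implies $\Esc_j$ for $O=\{w',0\}$ and $B=\{0\}$, and here $G_j\le C\log R$. By the second part of Proposition \ref{add} and the Cauchy--Schwarz inequality, $w'$ is a tip for some $j$ with probability at least $R^{-21\eta}n/g$. So \eqref{mecke} holds with $q=R^{-C\gamma-21\eta}n/g$.

It remains to bound the number of seeds. Let $\mathbf a$ be the earliest seed, at time $t$, and let $\mathbf a'$, at time $t'$, be as in Proposition \ref{seed}(b). Put $\Delta=|x-x'|$. By that proposition, $|\hgt(x)-\hgt(x')|\le\gamma\Delta+C$. By \eqref{climb} and \eqref{speed}, the red path $\bar\pi'$ climbs at least $cs-C\log R$ in time $s$. So within time $C\gamma\Delta+C\log R$ it is outside $\cC(\omega^+-\mathbf a)$, at distance at least $\Delta/2-C\log R$ from $x$. That point is a discrepancy caused by $\mathbf a$, and therefore
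\[
t'-t\ge c\Delta-C\log R .
\]
The same holds with $\mathbf a$ and $\mathbf a'$ exchanged, so $\Delta\le C\log R$. Each seed turns its head red, so there are at most $C\log^2R$ seeds. If $\gamma$ is small enough, \eqref{mecke} gives
\begin{equation}\label{caseone}
\Prob[\text{hit}]\ge R^{0.0003}(n/g)\Prob[E_1]-R^{-80}.
\end{equation}

\medskip
\emph{Case 2: a deep interval.} Here we use the fluctuations of the lead while the cluster builds its high point. Round $l_1$, $l_2$ and $U(l_1)$ on a grid of mesh $\gamma_1\rho/100$. This covers $E\setminus E_1$ by $O((R/\rho)^3)$ events $E'\subset E$ of the following form. For fixed $l_1,l_2,z$, with $\sigma=l_2-l_1\ge\rho/2$,
\[
\cC\subset W=\{y:\hgt(y)\le z+\gamma\dist(\lat(y),\{l_1,l_2\})\},
\]
and the cluster reaches height $z+0.9\gamma_1\sigma$ in the strip $\{l_1\le\lat\le l_2\}$.

Let $Q$ be the part of the strip with $|\hgt-z|\le\sigma$. Let $W_1$ be the part of $W\cap Q$ above height $z+\gamma_1\sigma/4$, and let $W_0=W\setminus W_1$. Note that $W_1$ is at distance at least $c\sigma$ from the complement of $Q$. Choose independent uniform slopes $q_j\in J_j$, and put $H_j=\{\varphi_j\ge K_0R\}$ and $\Gamma=R^{1/20}$.

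Cut the time interval $[0,R^3]$ into \emph{phases} $[t_0,t_0+\delta]$ of length $\delta=\rho/\log R$. A phase is \emph{admissible} if at time $t_0$ the window has not been hit, all occupied sites are in $W$, and one of them lies in $Q$ above height $z+\gamma_1\sigma/2$.

For such a phase, start an auxiliary chase-escape process on $\mathbb{Z}^2$ at time $t_0$ from the configuration in $Q$. If there is no blue site, add one at the bottom of $Q$. Drive it by the true arrows in the cone $\{(y,s):\dist(y,Q)\le C_0(s-t_0)\}$, and by independent arrows elsewhere. By \eqref{speed}, during the phase it agrees with the true process within distance $C\delta$ of $W_1$, and both processes stay within $C\delta$ of $W$.

Let $G_j$ and $X$ refer to the auxiliary process, and let $[G_j]$ be the sum of the squared jumps over the phase. Let $t_*$ be the first time that $X\ge g$, or the end of the phase. (We also stop, on a negligible event, if the process strays a distance $R$ from $Q$.) If $X_{t_0}<g$, then $X_{t_*}\le2g$, and by Proposition \ref{sub}
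\[
\E\sum_j\min([G_j],\Gamma^2)\le3\Gamma\E X_{t_*}+n\Gamma^2\Prob[X_{t_*}\ge g]\le4\Gamma\E X_{t_*}.
\]
Let $\Esc=\bigcup\Esc_j$, defined from the auxiliary state at time $t_*$. Given the past at time $t_0$, Proposition \ref{add} shows that
\begin{equation}\label{phase}
\Prob[\Esc]\ge\frac{R^{-4\eta}}{g\Gamma}\,\E\sum_j\min([G_j],\Gamma^2)
\end{equation}
up to a negligible error. This also holds if $X_{t_0}\ge g$, since $n\Gamma\le g$.

Say that the phase is \emph{shielded} if, for $0\le s-t_0\le\sqrt KR$, every site $y$ that is occupied at time $s$ and has $|y|\le KR/2$ and $\dist(y,Q)>C_0(s-t_0)+\delta$ lies in $W$. This holds on $E'$. By \eqref{speed}, it is unchanged, outside a negligible event, when the arrows in the cone are erased. So given the past it is independent of the auxiliary process, up to a negligible error.

\begin{claim}\label{shield}
For regular arrows, if a phase is admissible and shielded and $\Esc$ occurs, then the window is first hit during $[t_0,t_0+CR]$.
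\end{claim}

\begin{proof}
Let $\Esc_j$ occur, and let $O$ be the auxiliary occupied set at time $t_*$. Call $(y,s)$ \emph{late} if $y$ is within $C\delta$ of $W_0$ and $s\ge t_0+(\dist(y,Q)-C\delta)/C_0$. By \eqref{tilt} and admissibility, a late point has
\[
\varphi_j(y)\le\max\nolimits_O\varphi_j-c\gamma_1\sigma+C\gamma\dist(y,Q).
\]
Since $\delta$ and $g$ are $o(\sigma)$ and $\gamma$ is small, no path from a late point reaches $H_j$ by the deadline $t_*+S_j$. So the escaping path starts near $W_1$, at a site that is red in the true process, and it stays in the cone.

Suppose it contains a blue point of the true process. Follow the ancestry of that point back until time $t_*$, or until $\dist(y,Q)>C_0(s-t_0)+\delta$. In the second case, shielding shows that we have reached a late point. In the first case we have reached a late point, or an auxiliary blue site near $W_1$, from which the ancestry stays in the cone. All of these are impossible. So the escaping path is red, and it crosses the goal.
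\end{proof}

\begin{claim}\label{qv}
On $E'$, for regular arrows, the sum of $[G_j]$ over the admissible phases is at least $\Gamma^2$ for all $q_j$ outside half of $J_j$.
\end{claim}

\begin{proof}
Call a site of the strip \emph{leading} for the slope $q$ if, when it becomes occupied, its value of $y_1+qy_2$ is within $Cg$ of the current maximum over the occupied part of the strip. Let $N_q$ be the number of leading sites. The slopes for which a given site is leading form an interval.

Take two adjacent slopes in a grid of mesh $R^{-1/6}$. Their two maxima trace a monotone curve, which is covered by $CR/g$ squares of side $g$. Each square accounts for at most $Cg^2R^{1/6}$ sites that are leading for both slopes. Hence
\[
\int_{-\gamma_2}^{\gamma_2}N_q\,dq\le CR^2R^{-1/6}+CRgR^{1/3}\le CR^{11/6+2\eta}.
\]
The same computation, restricted to $\bigcup J_j$, whose measure is at least $c/\log^3R$, shows that $N_q\le R^{1.85}$ on all but a fraction $o(1)$ of $\bigcup J_j$. So for all but $o(n)$ indices $j$ this bound holds on at least half of $J_j$. The claim is to be read, and will be used, for these indices only.

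Let $\Phi_j$ be evaluated on the occupied part of the strip. During the admissible phases it increases by at least $c\sigma$. Sites that are not leading contribute negligibly. Leading sites lie in $W_1$, and each causes the same jump in the auxiliary $G_j$ as in $\Phi_j$, up to a negligible error. By the Cauchy--Schwarz inequality, the squares of these jumps add up to at least $c\rho^2/R^{1.85}\ge\Gamma^2$.
\end{proof}

The last step is the counting argument of Newman and Piza \cite{NP}. A related adaptive argument appears in \cite{AEK}.

Multiply \eqref{phase} by the conditional probability of shielding, and sum over admissible phases. By Claim \ref{shield} each hit is counted at most $CR/\delta$ times. By Claim \ref{qv},
\[
\frac{CR}{\delta}\Prob[\text{hit}]\ge cR^{-4\eta}\,\frac{n\Gamma}{g}\Prob[E']-R^{-80}.
\]
Summing over the $O(R^{0.003})$ events $E'$ and combining with \eqref{caseone} proves the proposition.
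\end{proof}

\section{Improving the odds.}\label{sec:improve}

Fix a window of scale $R$ with $o=0$. Choose an axis within angle $\pi/4$ of its normal and a good slope $p$, and write $v=v_p$. A \emph{column} is a set $\{10i\le y_\perp<10(i+1)\}$. Let $F(i)$ be the maximum of $\varphi$ over the part of $\cC$ in column $i$, and call the maximizer the \emph{top}. On $E$ we have $F(i)\le CR$ for $|i|=O(R)$.

Put $\kappa=\kappa_0/4$. We work in one of two settings.

\emph{Setting I.} For some fixed $\beta\in(0,1/2]$, all windows of large scale $r$ whose goal is parallel to $v$ have odds $r^{-\beta}$. Take $\psi$ and $N$ as in (i), and put
\[
\theta=R^{-\beta/(1+\beta)-3\eta},\qquad\alpha(s)=s^\kappa a(s)+\theta\log R,\qquad M=cR .
\]

\emph{Setting II.} All windows of large scale $r$ have odds $r^{-\eta}$, and $v+be$ is parallel to one of the $v_{p_k}$ of Proposition \ref{slopes}(a). Take $\psi$ and $N$ as in (ii), and put
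\[
R=b^{-30},\qquad\alpha(s)=s^{-1/5}+b\log R,\qquad M=R^{0.99}.
\]

\begin{proposition}\label{improve}
Let $E'\subset E$ be the event that $F\ge-CR$ on some interval $I$ of $M$ columns within distance $CR$ of the origin. In either setting,
\[
\Prob[\text{hit}]\ge R^{-2\eta}\,\frac{MN}{g}\Prob[E']-R^{-60}.
\]
\end{proposition}

\begin{proof}
Put $w(s)=s\alpha(s)$. This function is increasing, with $w(s)\ge s^{1/2}$ and $w(2s)\le Cw(s)$. For large $s$,
\begin{equation}\label{lane}
|z|\le Cs\ \text{ and }\ |z_\perp|\ge cw(s)\quad\Longrightarrow\quad\ell(z)-\psi(z_\perp)\ge cs^{1/2+\kappa}.
\end{equation}
In Setting I, Proposition \ref{slopes}(b) gives $\ell(z)\ge cs^{1/2+\kappa}$, and part (a) gives $\ell(z)\ge2\psi(z_\perp)$. In Setting II, the linear function $\varphi(z)+\theta_bz_\perp$ equals $\varphi_{p_k}$ at $v_{p_k}$ and is at least $\varphi_{p_k}$ at $v$. So it is at most $\varphi_{p_k}$ when $z_\perp\ge b\varphi(z)$. Use part (a) for $p_k$ if $z_\perp>0$, and for $p$ if $z_\perp<0$. This gives $\ell(z)-\psi(z_\perp)\ge cz_\perp^2/s\ge cs^{3/5}$.

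\medskip
\emph{Step 1: the cluster does not crowd a vacant line.} Let $h(r)$ be the best odds known so far for windows of scale $r$ with goal parallel to $v$, capped at $1$. Put $k(r)=\min(r^\eta/h(r),\,CR/r)$. Consider a segment of a column, of length at most $r^6$, within distance $CR$ of the origin. Call it \emph{$r$-crowded} if it is never occupied, while $\cC$ comes within distance $r$ of it at more than $k(r)$ places whose values of $\varphi$ are $r$-separated.

This is impossible if $k(r)=CR/r$, and in particular if $r\ge R/\log R$. Otherwise, cover both sides of the segment by windows of scale $Cr$ whose goals lie in the segment, and split them into boundedly many disjoint families. If the segment is crowded, then in some family no window is hit and $ck(r)$ windows are entered. By Proposition \ref{product} this has probability at most $\exp\{-cr^\eta\}$, and these bounds multiply for well separated segments. So, outside a negligible event, no segment is $r$-crowded with $r\ge T$.

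Small scales need a counting argument. Let $\Irr_x$ be the event that some path that starts within $CL$ of $x$ at time $t_x+1$ has duration $t\le T$ and displacement $z$ with $t<\mu(z)-e_L(z)$. It depends on arrows within $CT$ of $x$, and by \eqref{conc} it has probability at most $\exp\{-L^c\}$. A \emph{defect} is a site $x$ at which $\Irr_x$ occurs, a short-lived site, or an $r$-crowded segment with $cL^{1/2}\le r<T$.

Put $Z=\exp\{(\log\log R)^2\}$. The probability that some ball of radius $Z^3$ contains $\log R$ defects of one kind, at mutual distances at least $T^7$, is at most $CR^2(Z^Ce^{-L^c})^{\log R}$. This is smaller than any power of $R$, so we assume that it does not happen.

\medskip
\emph{Step 2: most columns are exposed.} Call column $i$ \emph{clear at scale $s$} if $F(i')\le F(i)+s$ whenever $|i'-i|\le w(s)$. We consider columns in the middle third of $I$ and dyadic scales $s\in[L,CR]$. All these columns are clear at the largest scale.

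Among $Z$ consecutive columns, those that are clear at all scales above $Z^2$ have their tops in a ball of radius $CZ^2$. So at most $T^CM/Z=o(M)$ such columns have their top within distance $T^7$ of a defect. We discard them.

Fix $s$ and a block of $s$ columns. We count the remaining columns of the block that are clear at all larger scales but not at $s$. By symmetry, consider those with $F(i')>F(i)+s$ for some $i'\in(i,i+w(s)]$. Choose a maximal set of them at mutual distances more than $w(s)$, and call these \emph{representatives}. Since they are clear at scale $s^2$, their values of $F$ lie in a range of length $Cs^2$. Cut this range into \emph{bands} of length $s/3$.

The column of the lowest representative is vacant above its top. Step 1, applied to this column with $r=Cs$, shows that at most $Ck(Cs)$ bands contain the top of a representative.

Now suppose that a representative $i$ is followed by another one in the same band, the next such being at a distance in $[r,2r)$. Both columns are vacant above that band. The top of $i'$ lies between them and is connected in $\cC$ to the rim. So $\cC$ crosses the whole of the next band between the two columns.

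Suppose that $m$ such representatives $i$ lie among $r$ consecutive columns. They belong to different bands. So $\cC$ comes within $Cr$ of the vacant part of the lowest of their columns at $cms/r$ separated places. By Step 1, $m\le Ck(Cr)r/s$. Sum this over the $O(s/r)$ groups of $r$ columns, and then over dyadic $r\in[w(s)/2,s]$. We find that the block has at most $Ck^*(s)\log s$ representatives, where
\[
k^*(s)=\max\{k(r):cs^{1/2}\le r\le Cs\}.
\]

The total number of columns lost at all scales is therefore at most
\begin{equation}\label{lost}
C\sum_s(M+s)\,\alpha(s)\,k^*(s)\log s .
\end{equation}
In Setting I, Proposition \ref{first} gives $k^*(s)\le Cs^{(\eta-\kappa_0)/2}/a(s)$. Hence $s^\kappa a(s)k^*(s)\le s^{-\kappa_0/8}$. Also $k(r)\le CR^{\beta/(1+\beta)+\eta}$ for all $r$, so $\theta k^*(s)\le CR^{-2\eta}$. In Setting II we have $k^*(s)\le Cs^{2\eta}$ and $s\alpha(s)\le R^{0.97}$. In both settings \eqref{lost} is $o(M)$.

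Let $\mathcal{X}$ be the set of long-lived tops $x$ of columns that are clear at all scales and satisfy $\Prob[\Irr_x\mid\cG]\le T^{-5}$. By the count of defects and Markov's inequality given $\cG$, the last condition removes at most $T^{C}M/Z$ columns. So $|\mathcal{X}|\ge M/4$ on $E'$, outside a negligible event.

\medskip
\emph{Step 3: flights.} For $x\in\mathcal{X}$, let the needle climb the column of $x$, with $\varphi$ increasing, to a site $w$ with $\varphi(w-x)=20L+O(1)$. Halfway up, where there is room because the column is clear, it passes around a unit square. Use one half-plane $H=\{\varphi\ge d\}$ for all $x$, with $d$ uniform on $[K_0R/2,3K_0R]$. For each $x$ choose $S-t_1$ as in Proposition \ref{tips}. By that proposition, with conditional probability at least $cN/g$ the point $(w,t_1)$ is a tip in $\omega^*$ and $\Irr_x$ fails.

We check that no source is then connected. Let $(y,t_1+t)$ be a connected source, and put $s=|y-x|+L$. The right side of \eqref{tip}, centered at $w$, must be nonnegative. This excludes the blue part of the needle. It also shows that either $|y_\perp-x_\perp|\ge cs$ or $\varphi(y-x)\ge2L+cs$. In the second case $|y_\perp-x_\perp|\ge cw(s)$, because the column of $x$ is clear. So this last bound holds in both cases.

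The source is reached from some needle site $u$. By regularity and the failure of $\Irr_x$, we have $t\ge\mu(y-u)-Ce_L(y-u)$. Since $\varphi(u)\le\varphi(w)$, \eqref{lane} gives
\[
t\ge\varphi(y-w)+\psi(y_\perp-w_\perp)+cs^{1/2+\kappa}-Cs^{1/2+\eta}.
\]
This contradicts \eqref{tip}, as $\kappa>\eta$. The path from $w$ to $H$ ends at lateral distance $o(R)$ from $w$, by Proposition \ref{slopes}(a), and hence above the goal. So it is a flight.

\medskip
\emph{Step 4: the number of seeds.} Let $\mathbf a$ be the earliest seed, and suppose that $\mathbf a'$ is as in Proposition \ref{seed}(b). Let $S$ and $S'$ be their deadlines. The red path $\bar\pi'$ starts in $\cC(\omega^+-\mathbf a)$ and leaves that set by an arrow other than $\mathbf a$. The first point of $\bar\pi'$ outside that set is therefore a source for $\mathbf a$, and it is connected to $H\times\{S'\}$. So $S'>S$. In the same way, $\bar\pi$ leaves $\cC(\omega^+-\mathbf a')$ by an arrow other than $\mathbf a'$, so $S>S'$.

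This contradiction shows that every later seed belongs to the pattern of $\mathbf a$. So there are at most $CL$ seeds, and \eqref{mecke} finishes the proof.
\end{proof}

\begin{proposition}\label{final}
There are arbitrarily large $R$ such that all windows of scale $R$ have odds $R^{1/10}$.
\end{proposition}

\begin{proof}
Fix two different good slopes. Since $a(r)\ge r^{-1/2}$, Proposition \ref{first} shows that Setting I holds with $\beta=1/2$ for both slopes and all four axes.

On $E$, the cluster contains a connected piece of diameter at least $R$ within distance $3R$ of $o$. For at least one of the two slopes, this piece meets $cR$ consecutive columns. So Proposition \ref{improve} shows that \emph{all} large windows have odds
\[
cR^{-2\eta}\cdot R\theta/g^2\ge R^{-\beta/(1+\beta)-10\eta}.
\]
Since $\eta$ is arbitrary, we may iterate. We conclude that for every $\beta>0$ all large windows have odds $R^{-\beta}$.

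Now use Setting II with one good slope. It is available for a sequence of values of $R$ tending to infinity, because $v_{p_k}\to v_p$. Suppose that $E$ occurs and $E'$ does not. Then the connected piece meets fewer than $M$ columns, so $\varphi$ varies by at least $cR$ on it. Moreover, some column within distance $CM$ of it has $F<-CR$. That column contains a $CM$-crowded segment, which has negligible probability by Step 1. So by Proposition \ref{improve} every window has odds
\[
R^{-2\eta}R^{0.99}R^{-0.3}/g\ge R^{1/10}.\qedhere
\]
\end{proof}

\section{The chase-escape model.}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{tail}]
Take $R$ as in Proposition \ref{final}, and tile the plane by squares of side $R_1=100K^2R$. Suppose that $\cC$ is finite and reaches distance $n$. The squares that meet $\cC$ form a finite connected set. This set is surrounded by a circuit of $m\ge cn/R$ squares that miss $\cC$, each touching the next and each touching a square that meets $\cC$. There are at most $C^m$ such circuits.

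Let $z$ be the center of a square of the circuit, and let $x\in\cC$ be nearest to $z$. The open ball around $z$ of radius $|z-x|\in[R_1/2,3R_1]$ is never occupied. So the window with normal $\nu=(z-x)/|z-x|$ and center $x+R\nu/2$ is entered and not hit. This remains true if the center is moved by $R/10$ and the normal by $1/(10K)$. We may therefore choose the window from a fixed list, one list for each square, whose size does not depend on $R$.

For large $m$, select $cm$ squares of the circuit that are far from each other and from the origin. Their windows are disjoint and initially vacant. By Proposition \ref{product}, for $\lambda$ close to $1$ the probability that some circuit of length $m$ occurs is at most
\[
C^m\big(3R^{-1/10}\big)^{cm},
\]
where $c$ and $C$ do not depend on $R$. Fix $R$ so large that this is at most $e^{-m}$, and sum over $m\ge cn/R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
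First let $\lambda=1$ and $t=Cn$. For a site $z$, let $\xi^z$ be the set of sites $y$ with a path from $(y,0)$ to $(z,t)$. If the origin is a leftmost site of $\xi^z$, then $(z,t)$ can be reached from the initial red particle and not from the initial blue one. So $z$ is red at time $t$.

With probability at least $1/2$, the set $\xi^0$ has a leftmost site at a distance between $n$ and $C'n$ from the origin. By translation invariance, some $z$ with $|z|\ge n$ is red at time $t$ with probability at least $c/n^2$.

Fix $n$ so large that $c/n^2$ exceeds the bound in Theorem \ref{tail}. The probability that $\cC$ reaches distance $n$ is determined by a finite Markov chain, so it is continuous in $\lambda$. It therefore exceeds that bound for all $\lambda$ in some interval $[1,\lambda_0)$ with $1<\lambda_0\le\lambda_1$. For these $\lambda$, the cluster is infinite with positive probability.
\end{proof}

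\end{document}
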